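# Exact Separation at the Optimal Scale for Generally Correlated and Noncentral Sample Covariance Matrices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study sample covariance matrices whose independent columns have individual means and correlations. Zhuang, Zhang, Xu, and Song showed that fixed intervals outside the limiting support contain no eigenvalues, assuming $4+\varepsilon$ moments and two analytic conditions on a fixed-point system. We remove both conditions, allow arbitrary means, determine the number of eigenvalues on either side of every gap, and find the optimal distance to the support. For each $q\ge4$, exact separation of the singular values holds almost surely at distance $o(n^{2/q-1/2})$ throughout the model class if and only if the entries have a finite $q$-th moment. For Gaussian entries the optimal distance is of order $\sqrt{\log n/n}$. These results follow from a general inequality. In particular, the spectrum of every $d\times d$ Hermitian Gaussian matrix lies within $O(v\sqrt{\log d})$ of that of its free model, where $v^2$ is the norm of the covariance of the entries.

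## I. Introduction

Let $\Sigma$ be a $p\times n$ data matrix with independent columns, and let $S=\Sigma\Sigma^*$. When $p$ and $n$ grow together, the empirical distribution of the eigenvalues of $S$ approaches a deterministic law, the first example being that of Marčenko and Pastur [2]. This approximation cannot detect a few stray eigenvalues. Signal detection and linear precoding, however, depend on whether any eigenvalue enters a gap of the limiting support, and on how many lie beyond it.

We answer both questions when each column has its own mean and correlation matrix. Without regularity assumptions the gaps may shrink with $n$, so we also determine how close to the support the answers remain valid.

### A. Related Works

*1) No-Eigenvalue Property and Exact Separation:* For i.i.d. entries, a finite fourth moment is sufficient [3] and necessary [4] for almost sure convergence of the largest eigenvalue. For centered columns with a common correlation, Bai and Silverstein proved the no-eigenvalue property [5] and exact separation [6]. The information-plus-noise model was treated in [7], [8], centered Gaussian columns with different correlations in [9], and Kronecker matrices in [10].

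The closest work is [1], which introduced the problem considered here. Its Theorem 2 excludes eigenvalues from a fixed interval $[a,b]$, $a>0$, outside the support. Besides $4+\varepsilon$ moments, it requires bounded means, lower bounds on the dimensions and on the traces of the correlations, boundary values of the fixed-point solutions, and a lower bound on $|\tilde\delta_j|$ and $|1+\delta_j|$ over $[a,b]$. Exact separation is left open there.

*2) Distance to the Support:* The strongest general bounds known to us come from intrinsic freeness [11], [12] and universality [13]. For a sum of independent $d\times d$ Hermitian matrices of norm at most $R$, they bound the Hausdorff distance from the spectrum to that of a free model by a constant times

$$\sqrt{v\sigma}\,(\log d)^{3/4}+R^{1/3}\sigma^{2/3}(\log d)^{2/3}+R\log d. \tag{1}$$

Here $\sigma^2$ is the norm of the matrix variance, and $v^2$ is the norm of the covariance of the entries. In the Gaussian case only the first term appears. After truncation, (1) already gives a qualitative no-eigenvalue theorem, relative to the free spectrum, without the analytic conditions of [1]. For $p\asymp n$, its direct application compares with our results as follows.

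| Entries | Distance from (1) | This paper |
|---|---|---|
| Gaussian | $n^{-1/4}\log^{3/4}n$ | $n^{-1/2}\log^{1/2}n$ (optimal) |
| Bounded | $n^{-1/6}\log^{2/3}n$ | $n^{-1/2}\log n$ |
| $q>4$ moments | $n^{-(1/2-2/q)/3}\log^{2/3}n$ | $o(n^{-(1/2-2/q)})$ (optimal) |
| Four moments | no conclusion | $o(1)$ (optimal) |

Refinements for extreme eigenvalues and norms appear in [14]–[16]. Local laws such as [17]–[19] give finer information under additional structural or regularity assumptions.

### B. Contributions

*1) A General Separation Inequality:* We prove exact separation at distance $Cv\sqrt{\log d}$ for all Gaussian matrices. For independent summands of trace norm at most $R$, the distance is $C(v+R)\log d$. Neither bound involves $\sigma$, and both cover interior gaps.

*2) No Eigenvalues under Minimal Assumptions:* We prove the theorem of [1], together with exact separation, assuming only four moments and upper bounds on the dimensions and correlations.

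*3) Optimal Rates:* For each $q\ge4$, we characterize the finite $q$-th moment by the almost sure separation rate.

*4) Applications:* We obtain invertibility for zero-forcing precoding under four moments, and a sharp norm bound for correlated Gaussian matrices.

### C. Paper Outline

Section II describes the model, Section III states the results, and Section IV gives applications. Section V concludes. The tools and proofs are in Appendices A–D.

### D. Notations

We write $B^*$ for the adjoint, and $\|B\|$, $\|B\|_F$, $\|B\|_{\rm tr}$ for the spectral, Frobenius, and trace norms. The positive semidefinite order is $\preceq$, and a scalar in a matrix expression denotes a multiple of $I$. The imaginary unit is $\jmath$, and $\mathbb C^+$ is the upper half-plane. The letter $C$ denotes an absolute constant that may change between occurrences.

## II. Problem Statement

As in [1], let

$$\Sigma=A+Y\in\mathbb C^{p\times n},\qquad Y=n^{-1/2}\,[B_1x_1,\ldots,B_nx_n], \tag{2}$$

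where $x_j=(X_{1j},\ldots,X_{d_jj})^T$. The matrices $A$ and $B_j\in\mathbb C^{p\times d_j}$ are deterministic and may depend arbitrarily on $n$. Put $\Omega_j=B_jB_j^*$.

**Assumption 1** (On the Dimensions). There is a constant $c$ with $p\le cn$ and $d_j\le cn$ for all $j,n$.

**Assumption 2** (On the Randomness). $\{X_{ij}\}_{i,j\ge1}$ is an array of i.i.d. real or complex variables with $\mathbb EX_{11}=0$ and $\mathbb E|X_{11}|^2=1$.

**Assumption 3** (On the Correlations). There is a constant $\omega>0$ with $\|\Omega_j\|\le\omega$ for all $j,n$.

Nothing is assumed about $A$.

Given real numbers $t=(t_1,\ldots,t_d)$ and a compactly supported probability measure $\nu$, define the *separation error* $\mathsf{sep}(t,\nu)$ as the infimum of the $\epsilon>0$ such that, for every real $x$,

$$\operatorname{dist}(x,\mathsf{Supp}\,\nu)>\epsilon\quad\Longrightarrow\quad x\notin\{t_1,\ldots,t_d\}\ \text{ and }\ \#\{k:t_k>x\}=d\,\nu((x,\infty)). \tag{3}$$

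Thus (3) expresses both the no-eigenvalue property and exact separation. Moving each $t_k$ by at most $\delta$ changes $\mathsf{sep}$ by at most $\delta$, as one sees by applying (3) throughout $[x-\delta,x+\delta]$. By Weyl's inequalities, the separation error of the eigenvalues of a Hermitian matrix, or of the singular values of any matrix, is therefore 1-Lipschitz in the spectral norm.

## III. Main Results

For $z\in\mathbb C^+$, the fixed-point system of [1] reads

$$\delta_j=\tfrac1n\operatorname{Tr}\Omega_j\Theta,\qquad \tilde\delta_j=[\tilde\Theta]_{jj},\qquad 1\le j\le n, \tag{4}$$

where

$$\Theta=(-zP+AQ^{-1}A^*)^{-1},\qquad \tilde\Theta=(-zQ+A^*P^{-1}A)^{-1},$$

$$P=I+\tfrac1n\textstyle\sum_j\tilde\delta_j\Omega_j,\qquad Q=I+\operatorname{diag}(\delta_j).$$

**Proposition 1** (cf. [1, Proposition 1]). For any $A$ and $\{B_j\}$, the system (4) has a unique solution consisting of Stieltjes transforms of finite nonnegative measures on $[0,\infty)$. Moreover, $p^{-1}\operatorname{Tr}\Theta$ is the Stieltjes transform of a compactly supported probability measure $F^n$ on $[0,\infty)$.

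*Proof:* See Appendix C. ∎

Let $\nu_n$ be the image of $F^n$ under the square root, and let $\lambda_1\ge\cdots\ge\lambda_p$ be the eigenvalues of $S$. Our object of study is

$$\mathcal E_n=\mathsf{sep}\big((\sqrt{\lambda_1},\ldots,\sqrt{\lambda_p}),\nu_n\big).$$

### A. A Separation Inequality for Hermitian Matrices

Let $H=H_0+W$ be a $d\times d$ Hermitian matrix, with $H_0$ deterministic and $\mathbb EW=0$. Put $\mathcal S[B]=\mathbb E[WBW]$.

Let $\mathcal S_0$ be a positivity-preserving linear map satisfying $\operatorname{Tr}(B\,\mathcal S_0[B'])=\operatorname{Tr}(\mathcal S_0[B]B')$. By [25] and [26, Proposition 2.1], the Dyson equation

$$M(z)^{-1}=H_0-z-\mathcal S_0[M(z)],\qquad \Im M(z)\succ0,\quad z\in\mathbb C^+, \tag{5}$$

has a unique solution. It has the form $M(z)=\int(t-z)^{-1}\boldsymbol\mu(dt)$, where $\boldsymbol\mu$ is a positive semidefinite matrix measure of total mass $I$. Writing $\|\mathcal S_0\|$ for the norm induced by the spectral norm, the same result gives

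$$\mathsf{Supp}\,\boldsymbol\mu\subset\{t:|t|\le\|H_0\|+2\|\mathcal S_0\|^{1/2}\}. \tag{6}$$

Set $\rho=d^{-1}\operatorname{Tr}\boldsymbol\mu$, and let $\mathsf{sep}(H,\rho)$ be the separation error of the eigenvalues of $H$. Let $v>0$ satisfy

$$\mathbb E|\operatorname{Tr}BW|^2\le v^2\|B\|_F^2\quad\text{for all }B, \tag{7}$$

$$\pm(\mathcal S-\mathcal S_0)[G]\preceq v\,(I+\mathcal S_0[G^2])\quad\text{for all Hermitian }G. \tag{8}$$

If $\mathcal S_0=\mathcal S$, then (8) is automatic and $\rho$ is the spectral distribution of the free model of [11]. We allow $\mathcal S_0\ne\mathcal S$ because (4) does not depend on $\mathbb EX_{11}^2$.

**Theorem 1.** Assume (7) and (8), and let $\ell>0$.

(i) If $W=\sum_{i=1}^NZ_i$ with independent centered Hermitian $Z_i$ and $\|Z_i\|_{\rm tr}\le R$ almost surely, then

$$\mathbb P\big(\mathsf{sep}(H,\rho)>C(v+R)\ell\big)\le8d^2e^{-\ell}.$$

(ii) If the real and imaginary parts of the entries of $W$ are jointly Gaussian, then

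$$\mathbb P\big(\mathsf{sep}(H,\rho)>Cv\sqrt\ell\,\big)\le8d^2e^{-\ell}.$$

*Proof:* See Appendix B. ∎

**Remark 1.** The proof reveals the summands in random order and maintains two matrices, an approximate subsolution and supersolution of (5), which enclose a gap. Several ingredients have precedents.

- At an outer edge, such certificates are those of Lehner's formula [20], which is also used in the discrepancy work [24].
- Exchanging free summands for actual ones by random swaps appears in [21].
- Our update is a discrete form of the method of random characteristics [23], with a barrier shift in the spirit of [22].

The bounds in Theorem 1 come from combining these ideas with the variance estimate of Lemma 3 and a clipping step that keeps the certificates bounded.

### B. No Eigenvalues outside the Support

The first consequence is nonasymptotic and does not restrict the dimensions.

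**Theorem 2.** In (2), let the $X_{ij}$ be independent with mean zero and variance one, and let $\|\Omega_j\|\le\omega$. For each $\ell>0$, with probability at least $1-8(p+n)^2e^{-\ell}$,

$$\mathcal E_n\le\begin{cases}CK\ell\sqrt{\omega/n},&\text{if all }|X_{ij}|\le K,\\[2pt] C\sqrt{\omega\ell/n},&\text{if the }X_{ij}\text{ are real or complex Gaussian.}\end{cases}$$

*Proof:* See Appendix C. ∎

Our main result identifies the exact moment condition for each rate.

**Theorem 3.** Let Assumption 2 hold and let $4\le q<\infty$.

(i) If $\mathbb E|X_{11}|^q<\infty$, then every model satisfying Assumptions 1 and 3 obeys

$$n^{1/2-2/q}\,\mathcal E_n\xrightarrow{a.s.}0.$$

(ii) If $\mathbb E|X_{11}|^q=\infty$, there is a model satisfying Assumptions 1 and 3, with $\|A\|=1$, for which $\limsup_n n^{1/2-2/q}\mathcal E_n=\infty$ almost surely.

(iii) For real standard Gaussian entries, there is such a model for which $\liminf_n\sqrt{n/\log n}\,\mathcal E_n\ge1$ almost surely.

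*Proof:* See Appendix D. ∎

Taking $q=4$ gives the following extension of [1, Theorem 2].

**Corollary 1.** Let Assumptions 1–3 hold with $\mathbb E|X_{11}|^4<\infty$. Suppose that $[a,b]$, $a\ge0$, lies in a fixed open interval disjoint from $\mathsf{Supp}\,F^n$ for all large $n$. Then, almost surely for all large $n$, $S$ has no eigenvalue in $[a,b]$ and exactly $pF^n((b,\infty))$ eigenvalues above $b$.

*Proof:* The distance from $[\sqrt a,\sqrt b]$ to $\mathsf{Supp}\,\nu_n$ stays bounded below, while $\mathcal E_n\to0$. Apply (3). ∎

**Remark 2.** Optimality refers to the whole model class. The examples in (ii) and (iii) use rank-one correlations, which we permit and [1] does not. Regular models can have faster rates. For $q=4$, necessity already holds in the i.i.d. model [4].

## IV. Applications

### A. Zero-Forcing Precoding

Let $e_n^-$ and $e_n^+$ be the smallest and largest points of $\mathsf{Supp}\,F^n$. By (3),

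$$\sqrt{e_n^-}-\mathcal E_n\le\sqrt{\lambda_p}\le\sqrt{\lambda_1}\le\sqrt{e_n^+}+\mathcal E_n. \tag{9}$$

Consider a channel matrix (2) with $A=0$ and $B_j=\Omega_j^{1/2}$. The zero-forcing precoder studied in [1], [9] requires $S$ to be invertible.

**Corollary 2.** Let Assumption 2 hold with $\mathbb E|X_{11}|^4<\infty$. Suppose that $0<\liminf p/n\le\limsup p/n<1$ and that the eigenvalues of all $\Omega_j$ lie in a fixed compact subset of $(0,\infty)$. Then, almost surely, $\liminf_n\lambda_p\ge\liminf_ne_n^->0$.

*Proof:* Under these conditions on $p/n$ and $\Omega_j$, [9, Theorem 1] gives $\liminf e_n^->0$. Use (9) and Theorem 3. ∎

### B. Correlated Gaussian Noise

**Corollary 3.** Every centered Hermitian Gaussian $d\times d$ matrix $W$ satisfying (7) obeys

$$\mathbb E\|W\|\le2\|\mathbb EW^2\|^{1/2}+Cv\sqrt{\log(2d)}.$$

*Proof:* Take $H_0=0$ and $\mathcal S_0=\mathcal S$. The Cauchy–Schwarz inequality gives $\|\mathcal S\|\le\|\mathbb EW^2\|$. Use (6) and integrate the tail in Theorem 1(ii). ∎

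Diagonal matrices with i.i.d. entries show that the last term has the right order. We make no quantitative comparison of this corollary with the recent norm bounds of [15].

## V. Conclusion

Exact separation holds for generally correlated and noncentral sample covariance matrices under four moments, with no regularity condition on the fixed-point system. The distance to the support is optimal for each finite moment class and for Gaussian entries.

Three questions remain. We do not know whether the factor $\log n$ for bounded entries can be reduced to $\sqrt{\log n}$. Theorem 1(i) uses the trace norm of the summands, whereas (1) uses the spectral norm. Finally, unlike (1), our bounds do not assert that every point of the support is close to an eigenvalue.

## Appendix A: Mathematical Tools

The counting identity below is known as the band mass formula [27]. We include a proof in the generality needed here.

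**Lemma 1.** Outside $\mathsf{Supp}\,\rho$, the matrix $M(x)$ is Hermitian, invertible, and nondecreasing on each gap. It satisfies $\|M(x)\|\le1/\operatorname{dist}(x,\mathsf{Supp}\,\rho)$ and has exactly $d\rho((-\infty,x))$ negative eigenvalues. In particular, $\mathbb R\setminus\mathsf{Supp}\,\rho$ has at most $d+1$ components.

*Proof:* Since $\boldsymbol\mu$ is positive semidefinite, it vanishes off $\mathsf{Supp}\,\rho$. Its integral representation gives Hermiticity, monotonicity, and the norm bound. The identity $(H_0-z-\mathcal S_0[M])M=I$ extends to $x$ and gives invertibility.

For $z\in\mathbb C^+$, the eigenvalues of $M(z)$ lie in $\mathbb C^+$. Using principal logarithms, define

$$\Psi(z)=\operatorname{Tr}\log M-\tfrac12\operatorname{Tr}(M\mathcal S_0[M])+d\int\log(t-z)\,\rho(dt).$$

Differentiating (5) gives $M'=M(I+\mathcal S_0[M'])M$, and hence $\Psi'=0$. Also $\Psi(\jmath y)\to0$ as $y\to\infty$, because $-\jmath yM(\jmath y)\to I$. Thus $\Psi=0$. Taking imaginary parts as $z\to x$ proves the count. Different gaps give different integers in $\{0,\ldots,d\}$. ∎

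**Lemma 2.** Let $G_1,G_2$ be invertible Hermitian matrices with the same number of negative eigenvalues. If $G_1^{-1}\succ G_2^{-1}$, then $G_1\prec G_2$.

*Proof:* The ordered eigenvalues of $L_s=G_2^{-1}+s(G_1^{-1}-G_2^{-1})$ increase with $s$ and have the same signs at $s=0$ and $s=1$. So $L_s$ is invertible on $[0,1]$, and $\frac d{ds}L_s^{-1}\prec0$. ∎

**Lemma 3.** If $W$ satisfies (7), then for every $B$ and every deterministic Hermitian $G$,

$$\|\mathcal S[B]\|\le v^2\|B\|_{\rm tr},\qquad \mathbb E\big(\mathcal S[GWG]\big)^2\preceq v^4\|G\|^2\,\mathcal S[G^2].$$

*Proof:* For unit vectors $u,w,y,y'$, (7) gives $|u^*\mathcal S[yy'^*]w|\le\mathbb E|u^*Wy||y'^*Ww|\le v^2$. The singular value decomposition of $B$ yields the first bound.

For the second, fix $u$. Since $e_c^*\mathcal S[GWG]u=\operatorname{Tr}(WG\,\mathcal S[ue_c^*]\,G)$, (7) gives

$$\mathbb E\|\mathcal S[GWG]u\|^2\le v^2\|G\|^2\sum_c\|G\,\mathcal S[ue_c^*]\|_F^2=v^2\|G\|^2\sum_a\big\|\mathbb E[(GWu)_aW]\big\|_F^2.$$

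By duality, (7) also implies $\|\mathbb E[\xi W]\|_F^2\le v^2\mathbb E|\xi|^2$ for every scalar random variable $\xi$. The last sum is therefore at most $v^2\mathbb E\|GWu\|^2=v^2u^*\mathcal S[G^2]u$. ∎

**Lemma 4** (Freedman-type bound, following [28]). Let $\Xi_1,\Xi_2,\ldots$ be adapted Hermitian $d\times d$ matrices with $\|\Xi_j\|\le1/\beta$. Write $\mathbb E_{j-1}$ for expectation given the past. With probability at least $1-de^{-\ell}$,

$$\sum_{j\le r}\big(\Xi_j-\mathbb E_{j-1}\Xi_j-\beta\,\mathbb E_{j-1}\Xi_j^2\big)\preceq\ell/\beta\qquad\text{for all }r.$$

*Proof:* The inequality $e^y\le1+y+y^2$ on $[-1,1]$ and operator monotonicity of the logarithm give

$$\log\mathbb E_{j-1}e^{\beta\Xi_j}\preceq\beta\,\mathbb E_{j-1}\Xi_j+\beta^2\mathbb E_{j-1}\Xi_j^2.$$

Lieb's concavity theorem gives $\mathbb E\operatorname{Tr}e^{B+\Xi}\le\operatorname{Tr}e^{B+\log\mathbb Ee^\Xi}$ for deterministic Hermitian $B$. Hence the trace exponential of $\beta$ times the sum in the statement is a nonnegative supermartingale starting at $d$. Apply the maximal inequality. ∎

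**Lemma 5** (Matrix Bennett, [29, Theorem 6.1]). Let $Z_i$ be independent centered Hermitian $d\times d$ matrices with $\|Z_i\|\le R$ and $\|\sum_i\mathbb EZ_i^2\|\le\sigma^2$. For $r>0$,

$$\mathbb P\Big(\Big\|\sum_iZ_i\Big\|\ge rR\Big)\le2d\Big(\frac{e\sigma^2}{rR^2}\Big)^r.$$

## Appendix B: Proof of Theorem 1

We may assume $\ell\ge2$ and $d\le e^\ell$, since otherwise the bounds are vacuous. In (i), we may assume $R>0$.

### Step 1: Parameters

In (i), append zero summands, so that $N$ is as large as we wish.

In (ii), write $W=\sum_kg_kA_k$ with Hermitian $A_k$ and independent real standard Gaussians $g_k$. Replace $W$ by $\sum_{i\le N}Z_i$, where $Z_i=N^{-1/2}\sum_k\varepsilon_{ik}A_k$ and the $\varepsilon_{ik}$ are independent uniform signs. This preserves $\mathcal S$, (7), and (8). We have $\|Z_i\|_{\rm tr}\le R=R_0N^{-1/2}$ for a fixed $R_0>0$. By the central limit theorem and continuity of $\mathsf{sep}$, it suffices to prove (ii) for these sums with $N$ large.

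For $J\subset\{1,\ldots,N\}$, put

$$W_J=\sum_{i\in J}Z_i,\qquad \mathcal S_i[B]=\mathbb EZ_iBZ_i,\qquad \mathcal S_J=\sum_{i\in J}\mathcal S_i.$$

Let $v_J$ be the best constant in (7) for $W_J$. It is nondecreasing in $J$. Set $m_0=\lceil Ne^{-6\ell}\rceil$. For $m_0\le m\le N$, choose

$$\text{(i)}\quad\kappa_m=v+4R,\ \ \beta=\frac1{v+4R};\qquad\qquad\text{(ii)}\quad\kappa_m=v\sqrt{m/N},\ \ \beta=\frac{\sqrt\ell}v,$$

and put $\alpha_m=30\beta\kappa_m^2+9R$. In both cases $\kappa_m$ is nondecreasing, and for large $N$,

$$\kappa_m\ge\max\Big\{4R,\ v\sqrt{m/N},\ \max_{|J|=m}v_J\Big\},\qquad 4\beta R\le1,\qquad \frac{4\beta\|\mathcal S[I]\|+\alpha_m}m\le R. \tag{10}$$

Define

$$\epsilon_0=10\kappa_N+\frac\ell\beta+4\sum_{m=m_0+1}^N\frac{\alpha_m}m,\qquad \epsilon=\epsilon_0+4\kappa_N.$$

Since $\sum_{m>m_0}1/m\le6\ell$, we have $\epsilon\le C(v+R)\ell$ in (i). In (ii), $\sum_m\kappa_m^2/m\le v^2$ and $R\to0$, so $\epsilon\le Cv\sqrt\ell$ for large $N$.

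Fix a bounded interval $(a,b)$ disjoint from $\mathsf{Supp}\,\rho$, with $b-a\ge3\epsilon$, and let $k=d\rho((-\infty,a])$. We will prove the following.

> **Claim.** With probability at least $1-4de^{-\ell}$, $H$ has at least $k$ eigenvalues below $a+\epsilon$ and at least $d-k$ eigenvalues above $b-\epsilon$.

Apply the Claim to each bounded gap of length at least $3\epsilon$. In each unbounded gap, apply it to the interval of length $3\epsilon$ adjacent to the support. By Lemma 1 there are at most $d+1$ applications. Thus $\mathsf{sep}(H,\rho)\le2\epsilon$ outside an event of probability $8d^2e^{-\ell}$, which proves the theorem.

### Step 2: The Initial Barriers

Reveal the summands in an independent uniformly random order. When $m$ remain, call their index set $J_m$, and define for invertible Hermitian $G$

$$\Phi_m(G)=H-W_{J_m}-G^{-1}-\mathcal S_{J_m}[G]-\kappa_m^2G.$$

We construct adapted Hermitian matrices $G_m^-,G_m^+$. Call this pair *admissible* if both are invertible with $k$ negative eigenvalues, $G_m^-\preceq G_m^+$, and $\|G_m^\pm\|\le1/\kappa_m$. Call it *good* if, in addition,

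$$\Phi_m(G_m^-)\preceq a+\epsilon_0,\qquad \Phi_m(G_m^+)\succeq b-\epsilon_0.$$

To start, write $\kappa=\kappa_N\ge v$, and set

$$x_-=a+4\kappa,\qquad x_+=b-4\kappa,\qquad G_N^\pm=\big(M(x_\pm)^{-1}\pm2\kappa\big)^{-1}.$$

By Lemma 1, $\|M(x_\pm)\|\le1/(4\kappa)$. Hence $G_N^\pm$ has $k$ negative eigenvalues and norm at most $1/(2\kappa)$. By (5) and monotonicity of $M$,

$$(G_N^-)^{-1}-(G_N^+)^{-1}\succeq x_+-x_--4\kappa\succ0.$$

Lemma 2 shows that the pair is admissible.

For $G=G_N^-$ and $M=M(x_-)$, we have $G-M=2\kappa G^2(I-2\kappa M)\succeq\kappa G^2$. Therefore (5) and (8) give

$$\begin{aligned}\Phi_N(G)&=x_-+2\kappa-\mathcal S_0[G-M]-(\mathcal S-\mathcal S_0)[G]-\kappa^2G\\&\preceq x_-+2\kappa-\kappa\,\mathcal S_0[G^2]+v(I+\mathcal S_0[G^2])+\kappa\ \preceq\ a+8\kappa.\end{aligned} \tag{11}$$

In the same way, $\Phi_N(G_N^+)\succeq b-8\kappa$. So the initial pair is good.

### Step 3: The Update

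Suppose that $m>m_0$ and the pair at time $m$ is good. Abbreviate $J=J_m$, $\kappa=\kappa_m$, $\alpha=\alpha_m$, and $G=G_m^-$. Given the past, the next index $i$ is uniform in $J$, and $Z=Z_i$ has its original law given $i$. Put $J'=J\setminus\{i\}$ and

$$V=\tfrac1m\mathcal S_J[G^2],\qquad D=4\beta\kappa^2V+\frac\alpha m,\qquad U=Z-D.$$

Define

$$\tilde G=G-GUG,\qquad G_{m-1}^-=\max(\tilde G,-1/\kappa), \tag{12}$$

where the maximum is applied to the eigenvalues. The upper barrier is updated by the mirror rule: compute $D$ from $G_m^+$, use $U=Z+D$, and take $\min(\tilde G,1/\kappa)$. The sign change $(H_0,Z_i,G)\mapsto(-H_0,-Z_i,-G)$ exchanges the two rules and negates $\Phi_m$. It is therefore enough to do each calculation for the lower barrier.

We first show that the new pair is admissible. By (10), $0\preceq D\preceq R$, so $\|U\|\le2R$ and $\|UG\|\le1/2$. Thus $G(I-sUG)$ is invertible for $0\le s\le1$, and $\tilde G$ has $k$ negative eigenvalues. Clipping preserves this number. Moreover,

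$$T:=\tilde G^{-1}-G^{-1}=(I-UG)^{-1}U=U+UGU+UGTGU,\qquad \|T\|\le4R. \tag{13}$$

The eigenvalues of $\tilde G^{-1}$ have modulus at least $\kappa-4R$. Clipping moves those in $(-\kappa,0)$ to $-\kappa$, and hence changes $\tilde G^{-1}$ by at most $4R$. In total, the inverse of each barrier changes by at most $8R$.

Before the update, goodness gives

$$\begin{aligned}(G_m^-)^{-1}-(G_m^+)^{-1}&=\Phi_m(G_m^+)-\Phi_m(G_m^-)+\mathcal S_J[G_m^+-G_m^-]+\kappa^2(G_m^+-G_m^-)\\&\succeq b-a-2\epsilon_0\ \succ\ 16R.\end{aligned}$$

The difference of inverses thus remains positive definite. Lemma 2 and (12) yield

$$-1/\kappa\preceq G_{m-1}^-\preceq G_{m-1}^+\preceq1/\kappa. \tag{14}$$

Since $\kappa_{m-1}\le\kappa$, the new pair is admissible.

### Step 4: The Change of the Potential

Let $\tilde\Phi=H-W_{J'}-\tilde G^{-1}-\mathcal S_{J'}[\tilde G]-\kappa^2\tilde G$.

Clipping cannot increase this expression. Indeed, it increases $\tilde G$, the map $\mathcal S_{J'}$ preserves positivity, and $g\mapsto-1/g-\kappa^2g$ attains its minimum over $g<0$ at $-1/\kappa$. By (14), replacing $\kappa$ with $\kappa_{m-1}$ then adds at most $2(\kappa-\kappa_{m-1})$. Hence

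$$\Phi_{m-1}(G_{m-1}^-)\preceq\tilde\Phi+2(\kappa_m-\kappa_{m-1}). \tag{15}$$

Next, we have the identity

$$\tilde\Phi-\Phi_m(G)=Z-T+\mathcal S_i[G]+\mathcal S_{J'}[GUG]+\kappa^2GUG. \tag{16}$$

Using $0\preceq D\preceq R$ and $R\|G\|\le1/4$, we obtain

$$\begin{aligned}ZGD+DGZ&\preceq D+ZGDGZ\preceq D+R\,ZG^2Z,\\ -DGD&\preceq D/4,\\ -UGTGU&\preceq8R\,(ZG^2Z+DG^2D)\preceq8R\,ZG^2Z+D/2.\end{aligned}$$

Together with (13), these give $Z-T\preceq3D-ZGZ+9R\,ZG^2Z$.

Since $D\succeq\alpha/m$ and $\mathcal S_i[G^2]\preceq I$, we have $\mathcal S_{J'}[GDG]\succeq\alpha V-\alpha/m$. Also $\kappa^2GDG\succeq4\beta\kappa^4GVG$. Substituting in (16) and using $\alpha=30\beta\kappa^2+9R$,

$$\tilde\Phi-\Phi_m(G)\preceq\Xi-9RV-\beta\big(18\kappa^2V+4\kappa^4GVG\big)+\frac{4\alpha}m, \tag{17}$$

where

$$\Xi=\underbrace{9R\,ZG^2Z}_{\xi_1}+\underbrace{\mathcal S_i[G]-ZGZ}_{\xi_2}+\underbrace{\mathcal S_{J'}[GZG]}_{\xi_3}+\underbrace{\kappa^2GZG}_{\xi_4}.$$

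Write $\mathbb E'$ for expectation over $(i,Z_i)$ given the past. Then $\mathbb E'ZG^2Z=V$. The last three terms are centered given $i$, so $\mathbb E'\Xi=9RV$.

By (10) and Lemma 3, the four terms have norms at most $9R/16$, $R/2$, $R$, and $R$. Hence $\|\Xi\|\le4R\le1/\beta$. Their second moments satisfy

$$\mathbb E'\xi_1^2\preceq81R^4\kappa^{-2}V,\qquad \mathbb E'\xi_2^2\preceq\mathbb E'(ZGZ)^2\preceq R^2V,\qquad \mathbb E'\xi_4^2=\kappa^4GVG.$$

For the remaining term, write $\xi_3=\mathcal S_J[GZG]-\mathcal S_i[GZG]$. Apply Lemma 3 to $W_J$ and to each $Z_h$, $h\in J$. Independence gives

$$\mathbb E'\xi_3^2\preceq\frac2m\sum_{h\in J}\Big(\mathbb E\big(\mathcal S_J[GZ_hG]\big)^2+\mathbb E\big(\mathcal S_h[GZ_hG]\big)^2\Big)\preceq4\kappa^2V,$$

with $G$ and $J$ held fixed. Since $\Xi^2\preceq4\sum_r\xi_r^2$ and $R\le\kappa/4$,

$$\mathbb E'\Xi^2\preceq18\kappa^2V+4\kappa^4GVG.$$

Combining this with (15) and (17), we conclude that

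$$\Phi_{m-1}(G_{m-1}^-)-\Phi_m(G_m^-)\preceq\Xi-\mathbb E'\Xi-\beta\,\mathbb E'\Xi^2+\frac{4\alpha_m}m+2(\kappa_m-\kappa_{m-1}). \tag{18}$$

### Step 5: The Barriers Remain Good

Stop the construction at the first pair that is not good, and set all later increments $\Xi$ to zero. Apply Lemma 4 to the increments of each barrier.

Outside an event of probability $2de^{-\ell}$, (11) and (18) show that every constructed pair, including the last, satisfies

$$\Phi_m(G_m^-)\preceq a+8\kappa_N+\frac\ell\beta+4\sum_{r>m_0}\frac{\alpha_r}r+2\kappa_N=a+\epsilon_0,$$

and likewise $\Phi_m(G_m^+)\succeq b-\epsilon_0$. Every constructed pair is admissible by Step 3. Hence all are good, and the construction reaches $m_0$.

### Step 6: The Remaining Summands

Let $J=J_{m_0}$ and $u=m_0/N$, so that $u\le2e^{-6\ell}$ for large $N$. By (7),

$$\mathbb E\|W_J\|_F^2=\mathbb E\operatorname{Tr}\mathcal S_J[I]=u\,\mathbb E\|W\|_F^2\le ud^2v^2.$$

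By Markov's inequality, both $\|W_J\|_F^2$ and $\operatorname{Tr}\mathcal S_J[I]$ are at most $ue^{3\ell}v^2$ outside an event of probability $2e^{-\ell}$. Since $\kappa_{m_0}\ge v\sqrt u$, we then have

$$\|W_J\|\le v,\qquad \|\mathcal S_J[G_{m_0}^\pm]\|\le2v,\qquad \kappa_{m_0}^2\|G_{m_0}^\pm\|\le\kappa_N.$$

Goodness at time $m_0$ now gives

$$H-(a+\epsilon)\preceq(G_{m_0}^-)^{-1},\qquad H-(b-\epsilon)\succeq(G_{m_0}^+)^{-1}.$$

Both right-hand sides have $k$ negative and $d-k$ positive eigenvalues. The min-max principle proves the Claim. ∎

## Appendix C: Proofs of Proposition 1 and Theorem 2

Let $d=p+n$ and

$$H=\begin{bmatrix}0&\Sigma\\\Sigma^*&0\end{bmatrix},\qquad H_0=\begin{bmatrix}0&A\\A^*&0\end{bmatrix}.$$

Put $b_{ij}=(B_je_i,0)\in\mathbb C^d$ and $f_j=e_{p+j}$. Then $W=H-H_0=\sum_{i,j}Z_{ij}$, where

$$Z_{ij}=n^{-1/2}\big(X_{ij}b_{ij}f_j^*+\overline{X}_{ij}f_jb_{ij}^*\big),\qquad \sum_ib_{ij}b_{ij}^*=\Omega_j\oplus0\preceq\omega.$$

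Define

$$\mathcal S_0[G]=\frac1n\sum_{i,j}\Big((f_j^*Gf_j)\,b_{ij}b_{ij}^*+(b_{ij}^*Gb_{ij})\,f_jf_j^*\Big).$$

This map has the properties required in (5). It depends only on the two diagonal blocks of $G$, and its values are block diagonal.

### A. Proof of Proposition 1

Write $z=\zeta^2$, with $\zeta$ in the open first quadrant. For $t\ge0$,

$$\frac\zeta{t^2-\zeta^2}=\frac12\Big(\frac1{t-\zeta}+\frac1{-t-\zeta}\Big). \tag{19}$$

Given a solution of (4) in the stated class, (19) shows that $\Im(\zeta P)\succ0$ and $\Im(\zeta Q)\succ0$. Hence

$$M=\begin{bmatrix}-\zeta P&A\\A^*&-\zeta Q\end{bmatrix}^{-1} \tag{20}$$

has positive definite imaginary part. By Schur complements, its diagonal blocks are $\zeta\Theta$ and $\zeta\tilde\Theta$. Therefore $\mathcal S_0[M]=\zeta(P-I)\oplus\zeta(Q-I)$, and $M$ solves (5) at $\zeta$. This proves uniqueness.

Conversely, let $M$ solve (5), and put $\Gamma=I_p\oplus(-I_n)$. Then $-\Gamma M(-\bar\zeta)^*\Gamma$ also solves (5) at $\zeta$, so it equals $M(\zeta)$. The diagonal blocks $\boldsymbol\mu_{11},\boldsymbol\mu_{22}$ are consequently even measures. Set

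$$\Theta(z)=\int\frac{\boldsymbol\mu_{11}(dt)}{t^2-z},\qquad \tilde\Theta(z)=\int\frac{\boldsymbol\mu_{22}(dt)}{t^2-z},$$

and define $\delta_j,\tilde\delta_j$ by (4). By (19), the diagonal blocks of $M$ are $\zeta\Theta$ and $\zeta\tilde\Theta$. Equation (5) becomes (20), and Schur complements recover the whole system. Finally, $F^n$ is the image of $p^{-1}\operatorname{Tr}\boldsymbol\mu_{11}$ under $t\mapsto t^2$. ∎

### B. Reduction to the Hermitian Matrix

From (20),

$$-\zeta PM_{11}+AM_{21}=I_p,\qquad M_{21}A-\zeta M_{22}Q=I_n.$$

Both $\operatorname{Tr}(P-I)M_{11}$ and $\operatorname{Tr}M_{22}(Q-I)$ equal $\zeta\sum_j\delta_j\tilde\delta_j$. Subtracting traces gives $\operatorname{Tr}M_{22}-\operatorname{Tr}M_{11}=(p-n)/\zeta$. Thus $\operatorname{Tr}\boldsymbol\mu_{22}$ and $\operatorname{Tr}\boldsymbol\mu_{11}$ agree away from zero, and

$$\mathsf{Supp}\,\rho\subset\{0\}\cup\pm\mathsf{Supp}\,\nu_n,\qquad d\rho((x,\infty))=p\,\nu_n((x,\infty))\quad(x\ge0). \tag{21}$$

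We claim that

$$\mathcal E_n\le3\,\mathsf{sep}(H,\rho). \tag{22}$$

Let $\epsilon>\mathsf{sep}(H,\rho)$ and $\operatorname{dist}(x,\mathsf{Supp}\,\nu_n)>3\epsilon$. The positive eigenvalues of $H$ are the positive singular values of $\Sigma$. If $x>\epsilon$, the conclusion of (3) therefore follows from (21). If $0\le x\le\epsilon$, then $\mathsf{Supp}\,\nu_n\subset(x+3\epsilon,\infty)$. Applying (3) for $H$ at $x+2\epsilon$ shows that all $p$ singular values exceed $x+2\epsilon$. The case $x<0$ is immediate.

### C. Proof of Theorem 2

We verify (7) and (8) with $v=\sqrt{2\omega/n}$. First,

$$\mathbb E|\operatorname{Tr}BW|^2\le\frac2n\sum_{i,j}\big(|f_j^*Bb_{ij}|^2+|b_{ij}^*Bf_j|^2\big)\le\frac{2\omega}n\|B\|_F^2,$$

because the two sums involve different off-diagonal blocks of $B$.

Second, for Hermitian $G$, the matrix $(\mathcal S-\mathcal S_0)[G]$ is the sum of

$$\frac1n\sum_{i,j}\mathbb E[X_{ij}^2]\,(f_j^*Gb_{ij})\,b_{ij}f_j^*$$

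and its adjoint. Let $u=(u',u'')\in\mathbb C^p\oplus\mathbb C^n$ be a unit vector. Applying Cauchy–Schwarz in $i$ and then in $j$,

$$\begin{aligned}|u^*(\mathcal S-\mathcal S_0)[G]u|&\le\frac2n\sum_j|u''_j|\,\big(\omega\,f_j^*G^2f_j\big)^{1/2}\big(u'^*\Omega_ju'\big)^{1/2}\\&\le2\sqrt{\omega/n}\,\big(u^*\mathcal S_0[G^2]u\big)^{1/2}\le v\big(1+u^*\mathcal S_0[G^2]u\big).\end{aligned}$$

If $|X_{ij}|\le K$, then $K\ge1$ and $\|Z_{ij}\|_{\rm tr}\le2K\sqrt{\omega/n}$. Theorem 1 and (22) give both assertions. ∎

## Appendix D: Truncation and Proof of Theorem 3

### A. Sufficiency

Write $Y(\cdot)$ for the linear map in (2) from arrays to $p\times n$ matrices. Fix $\delta>0$. Dropping the indices, define entrywise

$$\hat X=X\mathbf 1_{\{|X|\le\delta n^{2/q}\}},\qquad X^\circ=X\mathbf 1_{\{|X|\le n^{1/q}\}},$$

$$\tilde X=\frac{X^\circ-\mathbb EX^\circ}s,\qquad X'=\hat X-\mathbb E\hat X-\tilde X,$$

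where $s^2=\operatorname{Var}X^\circ\to1$.

The moment assumption gives $\sum_m4^m\,\mathbb P(|X|>\delta2^{2m/q})<\infty$. For $2^m\le n<2^{m+1}$, all entries used lie in a fixed rectangle of $O(4^m)$ positions. By Borel–Cantelli, almost surely for all large $n$,

$$\Sigma=\big(A+Y(\tilde X)\big)+Y(X')+Y(\mathbb E\hat X). \tag{23}$$

We treat the three terms in turn.

*The bounded part.* The entries $\tilde X$ are standardized and, for large $n$, bounded by $3n^{1/q}$. The measure $\nu_n$ does not depend on their law. Apply Theorem 2 with $\ell=4\log(p+n)$. By Borel–Cantelli, the separation error of $A+Y(\tilde X)$ is almost surely $O(n^{1/q-1/2}\log n)=o(n^{2/q-1/2})$.

*The large entries.* For large $n$, $|X'|\le3\delta n^{2/q}$. Let $\gamma_n^2=\mathbb E|X-X^\circ|^2$, so that $\gamma_n^2\le n^{2/q-1}\mathbb E|X|^q$. Since $|1-s|\le\gamma_n$, the $L^2$ distance from $X$ to $\tilde X$ is at most $2\gamma_n$. For large $n$, the $L^2$ distance from $X$ to $\hat X-\mathbb E\hat X$ is at most $\gamma_n$. Hence $\mathbb E|X'|^2\le9\gamma_n^2$.

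Apply Lemma 5 to the Hermitian dilation of $Y(X')$, with

$$R=3\delta\sqrt\omega\,n^{2/q-1/2},\qquad \sigma^2=9\gamma_n^2\,\omega\max(1,c),\qquad r=2q.$$

Here $\sigma^2/R^2=O(n^{-2/q})$, so the exceptional probability is $O(n^{-3})$. Almost surely, for all large $n$,

$$\|Y(X')\|\le6q\delta\sqrt\omega\,n^{2/q-1/2}.$$

*The mean.* We have $|\mathbb E\hat X|\le(\delta n^{2/q})^{1-q}\mathbb E|X|^q$. Therefore

$$\|Y(\mathbb E\hat X)\|_F\le\sqrt{c\omega n}\,|\mathbb E\hat X|=O(n^{2/q-3/2}).$$

By (23) and the Lipschitz property of $\mathsf{sep}$, almost surely $\limsup_nn^{1/2-2/q}\mathcal E_n\le6q\delta\sqrt\omega$. Letting $\delta\downarrow0$ along a sequence proves (i).

### B. Necessity and the Gaussian Lower Bound

Take $p=d_j=n$, $B_j=e_je_n^T$, and $A=\tau I$ with $|\tau|=1$. Then

$$\Sigma=\tau I+n^{-1/2}\operatorname{diag}(X_{n1},\ldots,X_{nn}),\qquad \|\mathcal S_0\|=1/n.$$

By (6), $\mathsf{Supp}\,\nu_n\subset[0,1+2n^{-1/2}]$. On the other hand, $\sqrt{\lambda_1}\ge1+n^{-1/2}\max_j\Re(\bar\tau X_{nj})$. Thus (9) gives

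$$\sqrt n\,\mathcal E_n\ge\max_{j\le n}\Re(\bar\tau X_{nj})-2. \tag{24}$$

If $\mathbb E|X_{11}|^q=\infty$, choose $\tau\in\{\pm1,\pm\jmath\}$ so that the positive part of $\Re(\bar\tau X_{11})$ has infinite $q$-th moment. For every $L>0$,

$$\sum_nn\,\mathbb P\big(\Re(\bar\tau X_{11})>Ln^{2/q}\big)=\infty.$$

The variables $\{X_{nj}:j\le n,\ n\ge1\}$ are independent. The second Borel–Cantelli lemma and (24) prove (ii).

For real standard Gaussian entries, take $\tau=1$ and fix $t\in(1,\sqrt2)$. The probabilities $\mathbb P(\max_{j\le n}X_{nj}\le t\sqrt{\log n})$ are summable, so (24) proves (iii). ∎
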